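\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}

\begin{document}

\title{The sharp entropy threshold for the spectral decomposition of three-dimensional flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $C^\infty$ surface diffeomorphism has finitely many homoclinic classes with entropy above any positive level \cite{BCS22}. We show that this is false for three-dimensional flows, and we find the exact range in which it survives. Every closed three-manifold carries a nonsingular $C^\infty$ flow with infinitely many classes of entropy larger than $\htop/2>0$.

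Conversely, for any $C^\infty$ flow, singular or not, measures taken in distinct classes have asymptotically at most half the entropy of their limit. This gives finiteness above every level larger than $\htop/2$, and above every positive level for classes carrying equilibrium states. Our construction also disproves a conjecture of Burguet--Luo--Yang.
\end{abstract}

\tableofcontents

\section{Introduction}

The recurrent part of a uniformly hyperbolic system splits into finitely many basic sets. Without uniform hyperbolicity, the natural pieces are the homoclinic classes of ergodic hyperbolic measures, and there may be infinitely many of them. Entropy restores finiteness in dimension two. The spectral decomposition theorem of Buzzi--Crovisier--Sarig \cite{BCS22} says that, for a $C^\infty$ surface diffeomorphism and any $a>0$, the ergodic measures with entropy larger than $a$ fall into finitely many classes.

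Three-dimensional flows are the continuous-time counterpart of surface diffeomorphisms, and much of the theory has been carried over to them. Buzzi--Crovisier--Lima \cite{BCL23} coded their homoclinic classes. Zang \cite{Zan25} proved that nonsingular $C^\infty$ flows with positive entropy have finitely many ergodic measures of maximal entropy (MMEs). Li--Liu \cite{LiL26} and Buzzi--Crovisier--Lima--Luo--Yang \cite{BCLLY26} extended this to flows with singularities.

The spectral decomposition theorem itself has resisted. For nonsingular $C^\infty$ flows, Burguet--Luo--Yang \cite[Theorem F]{BurLY25} obtained it when $a>\htop/2$. The factor $1/2$ comes from their estimate on long stable and unstable manifolds, and they conjectured that, for surface diffeomorphisms, this estimate holds without it.

\medbreak

This article settles the problem: the factor $1/2$ is a true feature of flows. We start from the argument by which Buzzi--Luo--Yang \cite{BuzLY24} control the number of MMEs of surface diffeomorphisms: an unstable curve trapped in small $su$-quadrilaterals produces no entropy. For flows, this idea gives one inequality in each direction of time. Their average is the bound with $1/2$, and the case of equality shows how to build a counterexample.

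\subsection{Main results}

Let $M$ be a closed connected Riemannian three-manifold. Let $X$ be a $C^r$ vector field on $M$, $r\in\{2,3,\dots,\infty\}$, with flow $\varphi_X^t$. Singularities of any kind are allowed. Entropies are those of the time-one map. Set
$$\lambda(X):=\lim_{t\to+\infty}\frac1t\log\max\big(\|D\varphi_X^t\|_{\sup},\|D\varphi_X^{-t}\|_{\sup}\big),$$
with $\lambda(X)/\infty:=0$. For $a\geq0$, let $\cN(X,a)$ be the number of homoclinic classes that contain an ergodic measure with entropy larger than $a$ (see Section~\ref{Sec:relation}).

\begin{theoremalph}\label{Thm:example}
Every $M$ carries a $C^\infty$ vector field $X$ without singularities such that $\htop(X)>0$ and
$$\cN\big(X,\tfrac12\htop(X)\big)=\infty.$$
\end{theoremalph}

At any higher level the number of classes is finite, and even locally bounded.

\begin{theoremalph}\label{Thm:finite}
Let $X$ be a $C^r$ vector field and let $a>\frac12\htop(X)+\frac{\lambda(X)}r$. Then $X$ has a $C^r$ neighborhood $\mathcal U$ such that $\sup_{Y\in\mathcal U}\cN(Y,a)<\infty$.
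\end{theoremalph}

For a single nonsingular $C^\infty$ vector field, this is the theorem of \cite{BurLY25} quoted above. Our proof is different, and it shows that equilibrium states are not subject to the threshold. Recall that an \emph{equilibrium state} of $\phi:M\to\mathbb R$ is an invariant probability measure maximizing $h(\mu)+\int\phi\,d\mu$.

\begin{theoremalph}\label{Thm:equilibrium}
Let $X$ be a $C^r$ vector field, $\phi$ a continuous function and $a>2\lambda(X)/r$. The ergodic equilibrium states of $\phi$ with entropy larger than $a$ belong to finitely many homoclinic classes.
\end{theoremalph}

\begin{Remark}
Suppose that $X$ is $C^\infty$ and nonsingular and that $\phi$ is H\"older continuous. Each class then contains at most one ergodic equilibrium state \cite[Corollary 1.2]{BCL23}. So finitely many of them have entropy above any given $a>0$, whatever the size of $\phi$. In particular their total number is finite if $\sup\phi-\inf\phi<\htop(X)$. This was known for $\sup\phi-\inf\phi<\htop(X)/2$ \cite[Corollary G]{BurLY25}.
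\end{Remark}

The semicontinuity theorem of \cite{BuzLY24} also has a version for flows.

\begin{Proposition}\label{Prop:usc}
Among $C^\infty$ vector fields, the number of classes containing an MME is upper semicontinuous at every $X$ with $\htop(X)>0$.
\end{Proposition}

We turn to the conjecture in \cite[Section 1.1]{BurLY25}. For a $C^\infty$ surface diffeomorphism $f$, the unstable manifold of $x$ is \emph{$\beta$-long} if it contains a curve $W$ with two properties. In the exponential chart at $x$, the curve $W$ is a $1/3$-Lipschitz graph over the $\beta$-ball of $E^u(x)$. Moreover $\angle(T_yW,E^u(x))\le d(x,y)/\beta$ for $y\in W$. The same definition applies to stable manifolds. Let $G_{\beta,c}$ be the set of points where both manifolds are $\beta$-long and $\angle(E^s,E^u)>c$.

The conjecture states that, if $\htop(f)>0$ and $1>\alpha_1>\alpha_2>0$, there are $\beta,c>0$ such that $m(G_{\beta,c})>\alpha_2$ for every ergodic $m$ with $h(m)\geq\alpha_1\htop(f)$. It is false.

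\begin{theoremalph}\label{Thm:conjecture}
Every closed surface has a $C^\infty$ diffeomorphism with ergodic measures $m_n$ of entropy larger than $\frac12\log2$ such that, for all $\beta,c>0$, one has $m_n(G_{\beta,c})=0$ for all large $n$.
\end{theoremalph}

All our positive results come from one inequality. The classes of $X$ that contain a measure of positive entropy form a countable family $(\mathcal C_i)$, and each contains a hyperbolic periodic orbit $O_i$. For an invariant measure $\mu$, let $\mu^i$ be the part of its ergodic decomposition made of the positive entropy measures in $\mathcal C_i$. We extend entropy to finite measures by homogeneity, so that $h(\mu)=\sum_ih(\mu^i)$. If $X_n\to X$, we write $O_{i,n}$ for the continuation of $O_i$, which is defined for large $n$.

\begin{theoremalph}\label{Thm:half}
Let $X_n\to X$ in the $C^r$ topology, and let $\nu_n$ be ergodic measures of $X_n$ with positive entropy converging weakly to $\mu$. Let $\mu^*$ be the sum of those $\mu^i$ for which $\nu_n$ is homoclinically related with $O_{i,n}$ for infinitely many $n$. Then
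$$\limsup_{n\to\infty}h(\nu_n)\le\frac{h(\mu)+h(\mu^*)}2+\frac{\lambda(X)}r.$$
\end{theoremalph}

\subsection{Some open problems}

\paragraph{Special flows.} Our example uses plugs and is not real-analytic. Is $\cN(X,a)$ finite for all $a>0$ when $X$ is real-analytic, or when $X$ is a $C^\infty$ Reeb vector field?

\paragraph{SRB measures.} Can a $C^\infty$ three-dimensional flow have infinitely many ergodic SRB measures with entropy bounded away from zero?

\paragraph{Finite smoothness.} We do not claim that the terms $\lambda(X)/r$ are optimal. Does Theorem~\ref{Thm:equilibrium} hold for all $a>\lambda(X)/r$?

\subsection{Outline of the proof}

The $su$-quadrilaterals and the dynamical Sard lemma are due to \cite{BCS22}. From \cite[Proposition 5.3]{BuzLY24} we take the idea of trapping unstable and stable curves separately and measuring the resulting loss of entropy by reparametrizations. There are three steps.
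\begin{enumerate}
\item Most of $\mu^i$ is covered by flow boxes over tiny quadrilaterals bounded by invariant manifolds of $O_i$.
\item If an unstable curve of $\nu_n$ escapes from such a quadrilateral, Sard's lemma gives $\nu_n\preceq O_{i,n}$.
\item Otherwise the time spent near $\mu^i$ contributes nothing to $h(\nu_n)$, apart from Yomdin's term $\lambda(X)/r$.
\end{enumerate}

Step 3 requires a new count. On a surface, a quadrilateral traps a whole unstable manifold. For a flow it traps only one component of the intersection of that manifold with a section, and this may be a very small part of it. We therefore follow a weighted tree of connected curves.

Reversing time gives a second estimate, but the two may involve different classes $\mathcal C_i$. The example exploits this. An orbit follows an arbitrary word in one horseshoe and then reads the same word backwards in a mirror copy. The first half is unpredictable from the past, and the second half from the future. The mirror principle and the plugs come from Wilson \cite{Wil66}. Creating horseshoes by small oscillations along a tangency goes back to Misiurewicz \cite{Mis73}. Here a single oscillation serves exponentially many words at once, which is why the entropy survives in class $C^\infty$.

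\subsection{Outline of the paper}

Sections \ref{Sec:NUH} and \ref{Sec:revisited} state the known results that we use. Sections \ref{Sec:setup} and \ref{Sec:geometry} prove Theorem~\ref{Thm:reduction}, the one-sided form of Theorem~\ref{Thm:half}. Section~\ref{Sec:proofs} deduces the positive results and builds the examples.

\section{Non-uniformly hyperbolic flows}\label{Sec:NUH}

\subsection{Invariant manifolds and homoclinic relations}\label{Sec:relation}

An ergodic measure is \emph{hyperbolic} if it gives no mass to singularities and has one positive and one negative exponent, besides the zero exponent of the flow direction. By Ruelle's inequality, positive entropy implies hyperbolicity. We identify a periodic orbit of saddle type with its invariant measure.

For a hyperbolic measure, almost every $x$ has strong unstable and stable manifolds $W^{uu}(x)$, $W^{ss}(x)$, which are $C^r$ curves \cite{BP07}. Their saturations by the flow are immersed surfaces $W^u(x)$, $W^s(x)$. The local strong manifolds vary $C^1$-continuously on compact sets of measure arbitrarily close to one, the Pesin blocks.

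We write $\nu\preceq\nu'$ if there are sets $A,A'$ with $\nu(A)>0$ and $\nu'(A')>0$ such that $W^u(x)$ has a transverse intersection with $W^s(y)$ for all $x\in A$, $y\in A'$. The measures are \emph{homoclinically related}, written $\nu\sim\nu'$, if $\nu\preceq\nu'$ and $\nu'\preceq\nu$. The equivalence classes of $\sim$ are the \emph{homoclinic classes}.

\subsection{Katok's horseshoes}

A \emph{horseshoe} is a transitive, locally maximal, one-dimensional hyperbolic set which contains no singularity and is not a periodic orbit. We use the following standard consequences of Katok's shadowing \cite{Kat80} and of the inclination lemma. See \cite[Section 2]{BCS22} for surfaces, \cite{BCL23} for flows, and \cite{LiY12,BCLLY26} for flows with singularities.

\begin{Theorem}\label{Thm:Katok}
For a $C^2$ vector field on $M$, the relation $\preceq$ is transitive. If $\nu$ is ergodic with $h(\nu)>0$, then:
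\begin{enumerate}
\item[(1)] there are horseshoes with entropy arbitrarily close to $h(\nu)$ whose periodic orbits are homoclinically related with $\nu$;
\item[(2)] if $O\sim\nu$ is a periodic orbit, then for $\nu$-almost every $x$, each compact disc in $W^u(x)$ is a $C^1$ limit of discs in $W^u(O)$. The same holds for stable manifolds.
\end{enumerate}
\end{Theorem}

\subsection{Entropy along unstable manifolds}

For a map $g$ and a set $Z$, let $r_g(k,\beta,Z)$ be the least cardinality of a $(k,\beta)$-spanning set of $Z$. The next statement follows from Ledrappier--Young \cite{LeY85}; see \cite[Theorem 2.2]{BuzLY24}.

\begin{Theorem}\label{Thm:LY}
Let $m$ be an ergodic measure of a $C^2$ diffeomorphism $g$, with exactly one positive exponent. If $Z$ is a set of positive measure whose points have Pesin local unstable curves $W^{uu}_{\rm loc}$, then
$$h(g,m)\le\sup_{x\in Z}\ \lim_{\beta\to0}\limsup_{k\to\infty}\frac1k\log r_g\big(k,\beta,Z\cap W^{uu}_{\rm loc}(x)\big).$$
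\end{Theorem}

\section{Yomdin's and Buzzi--Crovisier--Sarig's results revisited}\label{Sec:revisited}

In Sections \ref{Sec:revisited}--\ref{Sec:geometry}, the integer $r\ge2$ is finite.

\subsection{The reparametrization lemma}

Embed $M$ isometrically in a Euclidean space. For a curve $\sigma:[0,1]\to M$, put $\|\sigma\|_r:=\max_{1\le k\le r}\sup|\sigma^{(k)}|$. The Bowen balls of a vector field $Y$ are
$$B^Y_L(x,\varepsilon):=\{y:\ d(\varphi_Y^kx,\varphi_Y^ky)<\varepsilon\text{ for }k=0,\dots,L-1\}.$$

\begin{Theorem}[\cite{Yom87,Gro87,Buz97}]\label{Thm:Yomdin}
Given a $C^r$ vector field $X$ and $\delta>0$, there are $\varepsilon>0$, $C\ge1$ and a $C^r$ neighborhood $\mathcal U$ of $X$ with the following property. For $Y\in\mathcal U$, $L\ge1$, $x\in M$ and $\|\sigma\|_r\le1$, the set $\sigma^{-1}(B_L^Y(x,\varepsilon))$ is covered by the images of at most $Ce^{L(\lambda(X)/r+\delta)}$ maps $\psi:[0,1]\to[0,1]$ of class $C^r$ such that
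$$|\psi'|\le1\quad\text{and}\quad\|\varphi_Y^L\circ\sigma\circ\psi\|_r\le1.$$
\end{Theorem}

\subsection{Sard's theorem for horseshoes of flows}

\begin{Theorem}[\cite{BCS22}, Theorem 4.2]\label{Thm:Sard}
Consider a lamination of a surface whose leaves are $C^r$ curves varying $C^r$-continuously, and whose holonomies are Lipschitz. The leaves that are tangent somewhere to a given $C^r$ curve form a set of transverse Hausdorff dimension at most $1/r$.
\end{Theorem}

A \emph{section} is a smooth open disc whose closure is transverse to the vector field. An \emph{arc of $W^u(x)\cap\Sigma$} is a compact immersed arc of the leaf $W^u(x)$ contained in the section $\Sigma$.

\begin{Lemma}\label{Lem:Sard}
Let $\Lambda$ be a horseshoe of a $C^r$ vector field $Y$, with entropy larger than $\lambda(Y)/r$. Let $\Gamma$ be a finite union of $C^r$ curves in a section $\Sigma$, and let $\alpha$ be an arc of $W^u(z)\cap\Sigma$ with $z\in\Lambda$. Assume that every arc in $\Sigma$ close enough to $\alpha$ meets $\Gamma$. Then for some periodic orbit $P\subset\Lambda$, the set $W^u(P)\cap\Sigma$ meets a curve of $\Gamma$ transversely.
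\end{Lemma}

\begin{proof}
The arc $\alpha$ is transverse to the orbits in its leaf, so it is obtained by sliding a compact arc of $W^{uu}(z)$ along orbits. Flowing backwards, we see that $\alpha$ is the image of an arc $\alpha'$ by a holonomy of the flow. Here $\alpha'$ lies in the local unstable curve of a point $z'\in\Lambda$ in a small section $\Sigma'$. The holonomy is a $C^r$ local diffeomorphism near $\alpha'$.

Near $z'$, the set $\Lambda\cap\Sigma'$ is part of a horseshoe for a $C^r$ return map. Its local unstable curves form a lamination as in Theorem~\ref{Thm:Sard}; see \cite[Section 4]{BCS22}. By Manning's formula \cite{Man81}, the transverse dimension of any neighborhood of a leaf is at least the ratio of entropy to contraction rate for the MME of $\Lambda$. This ratio is the same for the flow and for the return map, so it exceeds $1/r$.

All leaves close to that of $z'$ meet the preimage of $\Gamma$. By Theorem~\ref{Thm:Sard}, one of them does so transversely. Transversality persists for nearby leaves, and periodic points are dense in $\Lambda$.
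\end{proof}

\section{The main reduction theorem - setup}\label{Sec:setup}

\begin{Theorem}\label{Thm:reduction}
Let $X_n\to X$ and $\nu_n\to\mu$ be as in Theorem~\ref{Thm:half}. Let $\cI$ be a set of indices such that, for each $i\in\cI$, the relation $\nu_n\preceq O_{i,n}$ fails for all large $n$. Then
$$\limsup_{n\to\infty}h(\nu_n)\le\sum_{i\notin\cI}h(\mu^i)+\frac{\lambda(X)}r.$$
\end{Theorem}

Since $\sum_ih(\mu^i)<\infty$, it is enough to treat finite sets $\cI$. The function $\lambda$ is upper semicontinuous by subadditivity, so we may also assume that $h(\nu_n)>\lambda(X_n)/r$ for all $n$. Put
$$\mu':=\sum_{i\in\cI}\mu^i,\qquad\mu'':=\mu-\mu'.$$
We must bound $\limsup h(\nu_n)$ by $h(\mu'')+\lambda(X)/r$. The order of the following choices matters: the flow boxes come before the time $L$, and the quadrilaterals come after it.

\subsection{Choose the scale and the flow boxes}

Fix $\delta>0$ and take $\varepsilon,C$ from Theorem~\ref{Thm:Yomdin}. Fix a partition $\cP$ into $p\ge2$ sets of diameter less than $\varepsilon/2$ with $\mu$-null boundaries.

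Every nonsingular point has an open neighborhood $B$ and a section $\Sigma$ with the following property. For $Y$ close to $X$ in the $C^1$ topology, there are $C^1$ maps $\pi_Y:\overline B\to\Sigma$ and $\tau_Y:\overline B\to[-1,1]$, depending continuously on $Y$, such that
$$y=\varphi_Y^{\tau_Y(y)}(\pi_Y(y)).$$
The measure $\mu'$ gives no mass to singularities. We can therefore choose finitely many such \emph{flow boxes} $(B_b,\Sigma_b)$, and open sets $B_b'$ with $\overline{B_b'}\subset B_b$, such that
\begin{equation}\label{eq:boxes}
\mu'\Big(M\setminus\bigcup_bB_b'\Big)<\frac\delta{\log p}.
\end{equation}
Choose $\rho\in(0,1)$ so that the following holds for all $Y$ close to $X$. Any set of diameter at most $\rho$ which meets $B_b'$ lies in $B_b$, and $\|Y\|_{\sup}\,\tau_Y$ varies on it by less than $\varepsilon/2$.

\subsection{Choose the time $L$ and the weights}

Write $\cP^L:=\bigvee_{k=0}^{L-1}\varphi_X^{-k}\cP$, and let $|\mu''|$ be the mass of $\mu''$. Fix an integer $L$ so large that
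\begin{equation}\label{eq:L}
\log(C\lceil1/\rho\rceil)+2<\delta L,\qquad
\sum_{A\in\cP^L}\mu''(A)\log\frac{|\mu''|}{\mu''(A)}\le L(h(\mu'')+\delta).
\end{equation}
For large $n$, each $A\in\cP^L$ is contained in a ball $B^{X_n}_L(\cdot,\varepsilon)$. Give it the weight
$$q(A):=\frac12\Big(\frac{\mu''(A)}{|\mu''|}+p^{-L}\Big),$$
where the first term is omitted if $\mu''=0$. Then $\sum_Aq(A)\le1$. The \emph{cost} $c(y):=-\log q(\cP^L(y))$ is nonnegative, bounded, and continuous at $\mu$-almost every point. Using the first term of $q$ for $\mu''$ and the second for $\mu'$, we get, for every Borel set $F$,
\begin{equation}\label{eq:cost}
\int_Fc\,d\mu\le\log2+L(h(\mu'')+\delta)+\mu'(F)\,L\log p.
\end{equation}

\subsection{Choose the transverse size $\eta$}

Choose $\eta>0$ such that, for $Y$ close to $X$, two points at distance at most $\eta$ remain $\varepsilon/2$-close under $\varphi^t_Y$ for $|t|\le L+1$.

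\begin{Lemma}\label{Lem:Bowen}
Let $Y$ be close to $X$. If a set $Z$ of diameter at most $\rho$ meets $B_b'$, and $\pi_Y(Z)$ has diameter at most $\eta$, then $Z\subset B_L^Y(z,\varepsilon)$ for any $z\in Z$.
\end{Lemma}

\begin{proof}
For $y,z\in Z$ and $0\le k<L$, compare $\varphi_Y^ky$ and $\varphi_Y^kz$ with $\varphi_Y^{k+\tau_Y(y)}(\pi_Y(z))$. The first distance is less than $\varepsilon/2$ by the choice of $\eta$, and the second by the choice of $\rho$.
\end{proof}

\section{The main reduction theorem - geometry}\label{Sec:geometry}

\subsection{$su$-Quadrilaterals in a section}

Let $O$ be a periodic orbit of saddle type. An \emph{$su$-quadrilateral} for $O$ is an open disc $Q$ with closure in a section $\Sigma$, bounded by two arcs of $W^s(O)\cap\Sigma$ and two arcs of $W^u(O)\cap\Sigma$ which alternate and meet transversely at the corners. It has a continuation under $C^1$-small perturbations of the vector field. The next lemma is the analogue of \cite[Proposition 2.19]{BCS22}.

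\begin{Lemma}\label{Lem:quad}
Let $\nu$ be ergodic for $X$ with $h(\nu)>0$, let $O\sim\nu$, and let $(B,\Sigma)$ be a flow box. For $\nu$-almost every $x\in B$, the point $\pi_X(x)$ lies in arbitrarily small $su$-quadrilaterals for $O$.
\end{Lemma}

\begin{proof}
Up to a null set, $B$ is a countable union of small compact subsets $K$ of Pesin blocks, on which Theorem~\ref{Thm:Katok}(2) holds. Project the local strong manifolds of the points of such a $K$ to $\Sigma$. In a suitable chart we get two continuous families of disjoint $C^1$ graphs, one nearly horizontal and one nearly vertical.

Each family is totally ordered, and only countably many of its members fail to be accumulated from both sides. Every single leaf $W^u(y)$ or $W^s(y)$ has measure zero, because $h(\nu)>0$. So for almost every $x\in K$, the point $\pi_X(x)$ is surrounded by arbitrarily small quadrilaterals bounded by two graphs of each family. By Theorem~\ref{Thm:Katok}(2), their sides are $C^1$ limits of arcs of $W^u(O)\cap\Sigma$ and $W^s(O)\cap\Sigma$.
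\end{proof}

Apply this lemma to the ergodic components of $\mu'$ and use \eqref{eq:boxes}. We obtain finitely many quadrilaterals $Q_\ell\subset\Sigma_{b(\ell)}$ of diameter less than $\eta$, each for some $O_i$ with $i\in\cI$, and open sets $Q_\ell'$ with $\overline{Q_\ell'}\subset Q_\ell$, such that the open set
$$U:=\bigcup_\ell\big\{y\in B'_{b(\ell)}:\ \pi_X(y)\in Q'_\ell\big\}$$
satisfies $\mu'(M\setminus U)<\delta/\log p$. Put $\tilde c:=c\cdot1_{M\setminus U}$. This function is bounded and is upper semicontinuous at $\mu$-almost every point. By \eqref{eq:cost},
\begin{equation}\label{eq:limcost}
\limsup_{n\to\infty}\int\tilde c\,d\nu_n\le\int\tilde c\,d\mu\le\log2+L(h(\mu'')+2\delta).
\end{equation}

\subsection{Unstable curves of $\nu_n$ are trapped}

\begin{Lemma}\label{Lem:trap}
Let $Y$ be a $C^r$ vector field and $Q\subset\Sigma$ an $su$-quadrilateral for $O$. Let $\nu$ be ergodic with $h(\nu)>\lambda(Y)/r$ and $\nu\not\preceq O$. Then for $\nu$-almost every $x$, every arc of $W^u(x)\cap\Sigma$ that meets $Q$ is contained in $\overline Q$.
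\end{Lemma}

\begin{proof}
Take a horseshoe $\Lambda$ as in Theorem~\ref{Thm:Katok}(1), with entropy larger than $\lambda(Y)/r$, and a periodic orbit $P_0\subset\Lambda$. Almost every $x$ lies outside $W^u(O)$ and satisfies Theorem~\ref{Thm:Katok}(2) for $P_0$.

Suppose that, for such an $x$, an arc of $W^u(x)\cap\Sigma$ joins $Q$ to $\Sigma\setminus\overline Q$. It is disjoint from the unstable sides of $Q$. Hence every nearby arc meets a stable side, and among these nearby arcs there is one in $W^u(P_0)$. Lemma~\ref{Lem:Sard}, applied to slight extensions of the stable sides, gives a periodic orbit $P\subset\Lambda$ with $P\preceq O$. Since $\nu\sim P$, this contradicts $\nu\not\preceq O$.
\end{proof}

\begin{Proposition}\label{Prop:trap}
For large $n$ and $\nu_n$-almost every $x$, every compact connected arc of a strong unstable curve in $W^u(x)$ which has diameter at most $\rho$ and meets $U$ is contained in a single ball $B_L^{X_n}(\cdot,\varepsilon)$.
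\end{Proposition}

\begin{proof}
For large $n$, the continuation $Q_{\ell,n}$ of $Q_\ell$ has diameter less than $\eta$. Moreover $\pi_{X_n}(y)\in Q_{\ell,n}$ whenever $y\in B'_{b(\ell)}$ and $\pi_X(y)\in Q'_\ell$. So, for some $\ell$, the given arc lies in $B_{b(\ell)}$ and its projection meets $Q_{\ell,n}$. By Lemma~\ref{Lem:trap} and the assumption on $\cI$, the projection is contained in $\overline{Q_{\ell,n}}$. Lemma~\ref{Lem:Bowen} concludes.
\end{proof}

\subsection{Bounding the entropy of $\nu_n$}

Fix a large $n$ and put $g:=\varphi_{X_n}^L$. The $g$-ergodic components of $\nu_n$ are translates of each other by the flow, so all have entropy $Lh(\nu_n)$. Choose one, $m$, with $\int\tilde c\,dm\le\int\tilde c\,d\nu_n$ and such that Proposition~\ref{Prop:trap} holds at $m$-almost every point. By Birkhoff's theorem there are $k_0$ and a set $Z$ of such points, with $m(Z)>0$, on which
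\begin{equation}\label{eq:Birkhoff}
\sum_{j=0}^{k-1}\tilde c(g^jy)\le kH\quad\text{for all }k\ge k_0,\qquad\text{where }H:=\int\tilde c\,d\nu_n+1.
\end{equation}

Fix $x\in Z$. A \emph{piece} is a curve $\sigma$ with $\|\sigma\|_r\le\rho$ contained in a forward iterate of $W^{uu}(x)$. Cover $W^{uu}_{\rm loc}(x)$ by finitely many pieces, the \emph{roots}. Put
$$N:=C\lceil1/\rho\rceil\,e^{L(\lambda(X)/r+\delta)}.$$
Apply Theorem~\ref{Thm:Yomdin} and cut $[0,1]$ into $\lceil1/\rho\rceil$ equal intervals. This shows that, for a piece $\sigma$, the preimage by $\sigma$ of any Bowen ball is covered by at most $N$ maps $\psi$ with $|\psi'|\le1$ for which $g\circ\sigma\circ\psi$ is again a piece. We use these pieces as the weighted \emph{children} of $\sigma$, as follows.
\begin{itemize}
\item If $\sigma$ meets $U$, it lies in one Bowen ball by Proposition~\ref{Prop:trap}. We cover all of it with at most $N$ children, each of weight $1/N$.
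\item If $\sigma$ does not meet $U$, then for each $A\in\cP^L$ we cover $\sigma^{-1}(A)$ with at most $N$ children, each of weight $q(A)/N$.
\end{itemize}
In both cases the weights of the children add up to at most one. Define the weight of a descendant of a root as the product of the weights along its ancestry. Then the $k$-th generation of each root has total weight at most one.

Let $y$ be a point of a root. We can follow $g^jy$ through the generations, choosing in the second case a child attached to $A=\cP^L(g^jy)$. In that case $g^jy\notin U$. So in both cases the weight of the $j$-th step is at least $N^{-1}e^{-\tilde c(g^jy)}$.

By \eqref{eq:Birkhoff}, for $k\geq k_0$ every $y\in Z\cap W^{uu}_{\rm loc}(x)$ is thus covered by a descendant of generation $k$ and weight at least $(Ne^H)^{-k}$. Each root has at most $(Ne^H)^k$ such descendants. Each of them parametrizes an arc of the root by a map whose first $k$ iterates under $g$ are $1$-Lipschitz. Hence, for every $\beta>0$,
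$$r_g\big(k,\beta,Z\cap W^{uu}_{\rm loc}(x)\big)\le{\rm const}(x,\beta)\,(Ne^H)^k.$$
Theorem~\ref{Thm:LY} gives $Lh(\nu_n)\le\log N+H$. By \eqref{eq:L} and \eqref{eq:limcost},
$$\limsup_{n\to\infty}h(\nu_n)\le h(\mu'')+\frac{\lambda(X)}r+4\delta.$$
Since $\delta$ is arbitrary, Theorem~\ref{Thm:reduction} is proved.\qed

\section{Proof of the main theorems and constructions}\label{Sec:proofs}

\subsection{Proof of Theorem~\ref{Thm:half}}

The case $r=\infty$ follows from the finite cases. Pass to a subsequence along which $h(\nu_n)$ converges to its upper limit $h$. By a diagonal extraction, we may assume that each of the relations $\nu_n\preceq O_{i,n}$ and $O_{i,n}\preceq\nu_n$ either holds for all large $n$ or fails for all large $n$. Let $\cI^u$ and $\cI^s$ be the sets of indices for which the first and the second relation hold, respectively.

Apply Theorem~\ref{Thm:reduction} to $X_n$ and to $-X_n$, and add the two inequalities:
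$$2h\le\sum_{i\in\cI^u}h(\mu^i)+\sum_{i\in\cI^s}h(\mu^i)+\frac{2\lambda(X)}r
\le h(\mu)+\sum_{i\in\cI^u\cap\cI^s}h(\mu^i)+\frac{2\lambda(X)}r.$$
The last sum is at most $h(\mu^*)$.\qed

\subsection{Proof of Theorems \ref{Thm:finite} and \ref{Thm:equilibrium} and Proposition~\ref{Prop:usc}}

\begin{proof}[Proof of Theorem~\ref{Thm:finite}]
Otherwise there are $X_n\to X$ with $\cN(X_n,a)>n$. We can then choose an ergodic $\nu_n$ with $h(\nu_n)>a$ which is related with none of those $O_{i,n}$, $i\le n$, that are defined. Along a subsequence $\nu_n\to\mu$, and $\mu^*=0$. Theorem~\ref{Thm:half} gives $a\le\frac12\htop(X)+\lambda(X)/r$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:equilibrium}]
Otherwise there are ergodic equilibrium states $\nu_n\to\mu$ in distinct classes with $h(\nu_n)>a$. Then $\mu^*=0$. If $\Pi$ denotes the pressure of $\phi$, then $h(\nu_n)=\Pi-\int\phi\,d\nu_n$ converges to $h:=\Pi-\int\phi\,d\mu$, and $h\ge h(\mu)$. Theorem~\ref{Thm:half} gives $h\le h/2+\lambda(X)/r$. Hence $a\le h\le2\lambda(X)/r$, a contradiction.
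\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:usc}]
Let $X_n\to X$, where $X_n$ has ergodic MMEs $\nu_n^1,\dots,\nu_n^k$ in distinct classes. Since horseshoes persist, Theorem~\ref{Thm:Katok}(1) gives $\liminf\htop(X_n)\ge\htop(X)$. Pass to a subsequence along which these $k$ sequences converge and each relation $\nu_n^j\sim O_{i,n}$ eventually holds or eventually fails.

For each $j$, Theorem~\ref{Thm:half} gives $h(\mu^*)\ge\htop(X)$, where $\mu$ is the limit of $\nu_n^j$. So some class $\mathcal C_{i(j)}$ contains an MME of $X$ and satisfies $\nu_n^j\sim O_{i(j),n}$ for large $n$. The map $j\mapsto i(j)$ is injective, so $X$ has at least $k$ such classes.
\end{proof}

\subsection{Construction of a mirror map}\label{Sec:mirror}

For a word $w=w_1\dots w_T$ of decimal digits, put $\langle w\rangle:=\sum_kw_k10^{-k}$, and let $\bar w$ be the reversed word. We write $1^n$ for the word made of $n$ digits $1$. Set
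$$J_d:=\Big[\frac d{10},\frac{d+1}{10}\Big],\qquad I_n:=\big[\langle1^n3\rangle,\langle1^n4\rangle\big],$$
and let $c_n$ be the center of $I_n$. For $n\ge2$ define
$$T_n:=10n^2,\qquad\theta_n(\xi):=\tfrac32\cos(10^{n+3}\pi\xi),\qquad e_n(\xi):=0.1+2c_n+10^{-n-1}\theta_n(\xi).$$
Note that $e_n$ takes values in $[0.32,0.33]$. Fix a smooth function $\chi$, equal to $1$ on $[-0.5,0.5]$, supported in $(-0.6,0.6)$, with $|\chi'|\le20$. Put
$$u(x,y):=\sum_{n\ge2}10^{-T_n}e_n(x)\,\chi\big(10^{n+1}(y-c_n)\big).$$
The $n$-th term has $C^k$ norm at most $C_k10^{kn-T_n}$, so $u$ is $C^\infty$. Also $|\partial_yu|<1$.

Take two disjoint copies $S^+,S^-$ of $[0,1]^2$ in the interior of a closed disc $\Delta$. Consider the strips $V_d:=J_d\times[0,1]$ and $H_d:=[0,1]\times J_d$, and the maps
$$F_d:V_d\to H_d,\qquad F_d(x,y)=\Big(10x-d,\frac{y+d}{10}\Big).$$
Define $f$ on a union $D$ of six disjoint rectangles:
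$$\begin{array}{lll}
V_d\subset S^+&\longrightarrow\ H_d\subset S^+,& f=F_d\quad(d=1,3),\\[2pt]
V_7\subset S^+&\longrightarrow\ V_7\subset S^-,& f(x,y)=(x,\,y+u(x,y)),\\[2pt]
H_d\subset S^-&\longrightarrow\ V_d\subset S^-,& f=F_d^{-1}\quad(d=1,3),\\[2pt]
R_{\rm out}:=J_1\times J_9\subset S^-&\longrightarrow\ R_{\rm in}:=J_1\times J_5\subset S^+,& f(x,y)=(y-0.8,\,0.7-x).
\end{array}$$
The six images are disjoint and all six maps preserve orientation. By the isotopy extension theorem, $f$ extends to a $C^\infty$ diffeomorphism of $\Delta$, isotopic to the identity by an isotopy supported in a closed disc $\Delta'\subset{\rm int}\,\Delta$.

The first and third lines define horseshoes $\Lambda^\pm\subset S^\pm$, each of entropy $\log2$. An \emph{excursion} is an orbit segment in $D$ between two consecutive visits to $R_{\rm in}$. An excursion from $(x,y)\in R_{\rm in}$ spends $T\geq1$ steps in $V_1\cup V_3$, following a word $w$ with $w_1=1$. It then reaches the point $(\xi,\zeta)\in V_7$ given by
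$$x=\langle w\rangle+10^{-T}\xi,\qquad\zeta=\langle\bar w\rangle+10^{-T}y.$$

\begin{Lemma}\label{Lem:excursion}
For every excursion there is $n\ge2$, its \emph{type}, such that $w$ ends with $31^n$ and $T=T_n$. The excursion lasts $2T_n+2$ steps and ends at
\begin{equation}\label{eq:return}
\big(y+e_n(\xi)-0.8,\ 0.7-x\big).
\end{equation}
\end{Lemma}

\begin{proof}
If $w$ ends with $31^n$ for some $n\ge2$, then $\zeta\in I_n$ and $u(\xi,\zeta)=10^{-T_n}e_n(\xi)$. Otherwise $u(\xi,\zeta)=0$.

Suppose that $u(\xi,\zeta)=0$ or that $T<T_n$. The orbit retraces its $T$ steps in $S^-$ and arrives at a height in $[0.5,0.64]$, which is outside $D$.

Suppose that $T>T_n$. After $T_n$ steps in $S^-$ the height is $t+e_n(\xi)$ with $t\in J_1\cup J_3$. It lies in $[0.42,0.73]$, again outside $D$.

So $T=T_n$. After $T_n$ steps in $S^-$ the orbit is at $(x,y+e_n(\xi))$. This point has height at least $0.82$, so it can belong to $D$ only if it lies in $R_{\rm out}$. Its image is \eqref{eq:return}.
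\end{proof}

Consider an orbit in $D$ that visits $R_{\rm in}$ infinitely often in both directions of time, at the points $(x_j,y_j)$, $j\in\mathbb Z$. Let $w^j,\xi_j,n_j$ be the data of the excursion starting at $(x_j,y_j)$. By \eqref{eq:return}, $y_j=0.7-x_{j-1}$ and
\begin{equation}\label{eq:recurrence}
x_{j+1}+x_{j-1}-2c_{n_j}=10^{-n_j-1}\theta_{n_j}(\xi_j).
\end{equation}
The word $w^j$ begins with $1$ and contains a $3$, so $x_j\in I_{k_j}$ for some $k_j\ge1$.

\begin{Lemma}\label{Lem:types}
For all $j$ one has $k_{j-1}=n_j=k_{j+1}$. In particular $n_{j+2}=n_j$.
\end{Lemma}

\begin{proof}
Put $l:=\min(n_j,k_{j-1})$ and use the coordinate $v=10^{l+1}(x-\langle1^l\rangle)$. Then $I_l=[3,4]$, while $I_i\subset[1.1,1.4]$ for $i>l$ and $I_i\subset[20,\infty)$ for $i<l$. Equation \eqref{eq:recurrence} gives:
\begin{itemize}
\item if $n_j<k_{j-1}$, then $v_{j+1}\in7-[1.1,1.4]+[-1.5,1.5]=[4.1,7.4]$;
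\item if $n_j>k_{j-1}$, then $v_{j+1}\le2.8-3+0.15<0$;
\item if $n_j=k_{j-1}$, then $v_{j+1}\in[1.5,5.5]$.
\end{itemize}
In the first two cases $x_{j+1}$ lies in no interval $I_i$, which is impossible. In the third case it can lie only in $I_l$.
\end{proof}

With $n=n_j$, it follows that the left side of \eqref{eq:recurrence} has modulus at most $10^{-n-1}$. So $|\theta_n(\xi_j)|\le1$. Call \emph{branches} the $10^{n+2}$ components of $\{\xi\in J_7:|\theta_n(\xi)|\le1\}$. The function $\theta_n$ maps each of them onto $[-1,1]$ with $|\theta_n'|\ge10^{n+3}$.

The \emph{symbol} of an excursion is the pair formed by its word and its branch. Given the symbol, \eqref{eq:recurrence} can be written as
\begin{equation}\label{eq:contraction}
x_j=\Theta_j(x_{j+1}+x_{j-1}),\qquad{\rm Lip}(\Theta_j)\le10^{-T_n}.
\end{equation}
Thus the sequence of symbols determines the orbit.

\begin{Proposition}\label{Prop:mirror}
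The map $f$ has the following properties.
\begin{enumerate}
\item[(1)] Every ergodic measure carried by $D$ has entropy at most $\log2$.
\item[(2)] For each $n\ge2$ there is a horseshoe $\Lambda_n\subset D$ with entropy larger than $\frac12\log2$, all of whose excursions have type $n$.
\item[(3)] The closure $\Lambda^*$ of $\Lambda^+\cup\bigcup_n\Lambda_n$ is contained in the interior of $D$.
\item[(4)] If $n\ne n'$, no orbit contained in $D$ is backward asymptotic to $\Lambda_n$ and forward asymptotic to $\Lambda_{n'}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Inside $D$, an orbit can pass from $S^-$ to $S^+$ only through $R_{\rm out}$. So an ergodic measure that gives no mass to $R_{\rm in}$ lives on $\Lambda^+$ or on $\Lambda^-$. For any other ergodic measure, the return map to $R_{\rm in}$ is coded injectively by the symbols, and the sequence of types is periodic. There are at most $2^{T_n}10^{n+2}\le2^{2T_n+2}$ symbols of type $n$, and the corresponding return time is $2T_n+2$. Abramov's formula gives the bound.

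(2) Use the words of length $T_n$ that begin with $1^n3$ and end with $31^n$, and the $10^{n+1}$ branches contained in $[0.74,0.75]$. For any sequence of such symbols, \eqref{eq:contraction} is the fixed point equation of a contraction of $I_n^{\mathbb Z}$. Its solution gives an orbit in $D$ with these symbols. Let $\Lambda_n$ be the union of these orbits.

The return map \eqref{eq:return} has derivative $\left(\begin{smallmatrix}\kappa&1\\-1&0\end{smallmatrix}\right)$ with $|\kappa|\ge10^{T_n+2}$. It preserves and expands the cone of slopes at most $10^{-T_n}$, and its inverse does the same for the corresponding vertical cone. Each symbol gives a full crossing of the square $I_n\times(0.7-I_n)$. So $\Lambda_n$ is a horseshoe, with entropy
$$\frac{(T_n-2n-2)\log2+(n+1)\log10}{2T_n+2}.$$
This exceeds $\frac12\log2$ because $10^{n+1}>2^{2n+3}$.

(3) Along these orbits, the expanding coordinate of a point of $V_d$ or $H_d$ ($d=1,3$) is mapped into $[0.1,0.92]$, and the contracting coordinate lies in $[0.1,0.8]$. Moreover $\xi\in[0.74,0.75]$, $\zeta\in I_n$, and the visits to $R_{\rm out}$ occur in $I_n\times(0.8+I_n)$. Since $I_n\subset[0.111,0.114]$, all these points stay a fixed distance away from $\partial D$.

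(4) Such an orbit would visit $R_{\rm in}$ infinitely often in both directions, with type $n$ in the distant past and type $n'$ in the distant future. This contradicts Lemma~\ref{Lem:types}.
\end{proof}

By \cite{BCS22}, the horseshoes $\Lambda_n$ belong to finitely many homoclinic classes of the diffeomorphism $f$. The connecting orbits must therefore leave $D$. A flow is able to stop all of them.

\subsection{Proof of Theorem~\ref{Thm:example}}

\paragraph{The suspension.} On the solid torus $\mathcal T:=\Delta\times\mathbb R/\mathbb Z$, use the isotopy to define a vector field with $t$-component $1$ whose return map to $\Delta\times\{0\}$ is $f$. We arrange that it equals $\partial_t$ for $t\in[0,1/2]$ and outside $\Delta'\times\mathbb R/\mathbb Z$.

\paragraph{The plugs.} By Proposition~\ref{Prop:mirror}(3), the compact set $\Delta'\setminus{\rm int}\,D$ is covered by finitely many closed round annuli contained in ${\rm int}\,\Delta\setminus\Lambda^*$. Give each annulus its own interval of $t$ in $(0,1/2)$, these intervals being disjoint. Over a slightly larger annulus, still in ${\rm int}\,\Delta\setminus\Lambda^*$, we insert Wilson's plug, as follows.

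Let $(\varrho,\vartheta)$ be polar coordinates in which the annulus is $\varrho_1\le\varrho\le\varrho_2$, and let $z$ be the $t$-coordinate measured from the center of the interval. Replace $\partial_z$ by
$$a(\varrho,z)\,\partial_z+b(\varrho,z)\,\partial_\vartheta,$$
where $a,b$ are smooth, with $a=1$ and $b=0$ near the boundary of the plug, and:
\begin{itemize}
\item $0\le a\le1$, the function $a$ is even in $z$, and it vanishes exactly on $[\varrho_1,\varrho_2]\times\{\pm z_0\}$ for some $z_0>0$;
\item $b$ is odd in $z$ and does not vanish where $a$ does.
\end{itemize}
The new field has no singularity. An orbit entering with $\varrho\in[\varrho_1,\varrho_2]$ never leaves the plug. Any other orbit leaves it with the same $(\varrho,\vartheta)$, since $\int b/a\,dz=0$, and no sooner than before. The only ergodic measures inside a plug are periodic.

\paragraph{The dynamics in $\mathcal T$.} An orbit that crosses $\Delta\times\{0\}$ infinitely often in both directions does so along an orbit of $f$, with return times at least $1$. This orbit of $f$ is either contained in $D$ or a fixed point outside $\Delta'$. By Proposition~\ref{Prop:mirror}(1) and Abramov's formula, the entropy in $\mathcal T$ is at most $\log2$.

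The flow has not been changed near the suspension of $\Lambda^*$. So the suspension of $\Lambda^+$ has entropy $\log2$, and the suspended horseshoes $\Lambda_n$ have entropy larger than $\frac12\log2$. By Proposition~\ref{Prop:mirror}(4), no orbit goes from one of these horseshoes to another. Their MMEs therefore lie in distinct homoclinic classes.

\paragraph{The extension to $M$.} Embed $\mathcal T$ in a ball of $M$. Since $M$ has zero Euler characteristic, it carries a nonvanishing vector field. All maps from $\mathcal T$ to the two-sphere are homotopic, so we may assume that this field equals $\partial_t$ on $\mathcal T$. Replace it inside $\mathcal T$ by the field built above.

A collar of $\partial\mathcal T$ consists of periodic orbits. Multiply the field by a positive function which equals $1$ on the rest of $\mathcal T$ and equals a small constant outside $\mathcal T$. If the constant is small enough, the entropy outside $\mathcal T$ is less than $\log2$. The resulting field $X$ has $\htop(X)=\log2$ and $\cN(X,\frac12\log2)=\infty$.\qed

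\subsection{Proof of Theorem~\ref{Thm:conjecture}}

Embed $\Delta$ in the given surface and extend $f$ by the identity. Let $m_n$ be the MME of $\Lambda_n$. We work in the coordinates of $S^\pm$, which affects only constants. Consider an excursion of $\Lambda_n$ starting at $(x,y)$, and write $T=T_n$.

The cone estimates show that the unstable manifold of $(x,y)$ contains a graph over $I_n$ with slope at most $10^{-T}$. Keep the part above the interval of radius $10^{-T-n-2}$ centered at $x$. When it reaches $V_7$, its slope is at most $10^{-3T}$, and it lies above twenty half-periods of $\theta_n$.

The passage to $S^-$ adds $10^{-T-n-1}\theta_n'(\xi)$ to the slope. This term takes values of both signs with modulus larger than $10^{-T}$. So the image has a horizontal tangent. The next $T$ iterates preserve the horizontal direction, and the length of the curve remains $O(10^{-n})$ throughout.

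At the point of the excursion in $R_{\rm out}$, the stable manifold also contains a graph over $I_n$ with slope at most $10^{-T}$. Backward iteration in $S^-$ decreases this slope. Hence, at every point of $\Lambda_n\cap S^-$:
\begin{itemize}
\item $E^s$ has slope at most $10^{-T}$;
\item the unstable manifold has a horizontal tangent at distance $O(10^{-n})$ along the leaf.
\end{itemize}
If this unstable manifold is $\beta$-long and $n$ is large, then $E^u$ makes an angle $O(10^{-n}/\beta)$ with the horizontal, and therefore with $E^s$.

The same computation, run backwards from $R_{\rm out}$, applies to $\Lambda_n\cap S^+$ with the stable and unstable manifolds exchanged. Given $\beta$ and $c$, we conclude that $\Lambda_n\cap G_{\beta,c}=\emptyset$ for all large $n$.\qed

\begin{thebibliography}{BCLLY26}

\bibitem[BP07]{BP07} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

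\bibitem[BurLY25]{BurLY25} D. Burguet, C. Luo and D. Yang, Effective SPR property for surface diffeomorphisms and three-dimensional vector fields, arXiv:2512.03515.

\bibitem[Buz97]{Buz97} J. Buzzi, Intrinsic ergodicity of smooth interval maps, \emph{Israel J. Math.} 100 (1997), 125--161.

\bibitem[BCL23]{BCL23} J. Buzzi, S. Crovisier and Y. Lima, Symbolic dynamics for large non-uniformly hyperbolic sets of three dimensional flows, preprint, 2023.

\bibitem[BCLLY26]{BCLLY26} J. Buzzi, S. Crovisier, Y. Lima, C. Luo and D. Yang, Symbolic dynamics for non-uniformly hyperbolic flows, arXiv:2608.14095.

\bibitem[BCS22]{BCS22} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, \emph{Ann. of Math.} 195 (2022), 421--508.

\bibitem[BuzLY24]{BuzLY24} J. Buzzi, C. Luo and D. Yang, Continuity properties of ergodic measures of maximal entropy for $C^r$ surface diffeomorphisms, arXiv:2412.19658.

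\bibitem[Gro87]{Gro87} M. Gromov, Entropy, homology and semialgebraic geometry, \emph{Ast\'erisque} 145--146 (1987), 225--240.

\bibitem[Kat80]{Kat80} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.

\bibitem[LeY85]{LeY85} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I, II, \emph{Ann. of Math.} 122 (1985), 509--574.

\bibitem[LiL26]{LiL26} M. Li and X. Liu, Thermodynamic formalism for singular flows, arXiv:2604.26936.

\bibitem[LiY12]{LiY12} Z. Lian and L.-S. Young, Lyapunov exponents, periodic orbits, and horseshoes for semiflows on Hilbert spaces, \emph{J. Amer. Math. Soc.} 25 (2012), 637--665.

\bibitem[Man81]{Man81} A. Manning, A relation between Lyapunov exponents, Hausdorff dimension and entropy, \emph{Ergodic Theory Dynam. Systems} 1 (1981), 451--459.

\bibitem[Mis73]{Mis73} M. Misiurewicz, Diffeomorphism without any measure with maximal entropy, \emph{Bull. Acad. Polon. Sci.} 21 (1973), 903--910.

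\bibitem[Wil66]{Wil66} F. W. Wilson, On the minimal sets of non-singular vector fields, \emph{Ann. of Math.} 84 (1966), 529--536.

\bibitem[Yom87]{Yom87} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987), 285--300.

\bibitem[Zan25]{Zan25} Y. Zang, Measures of maximal entropy for $C^\infty$ three-dimensional flows, preprint, 2025.

\end{thebibliography}

\end{document}
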